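\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}

\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Imm}{\mathrm{Imm}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\TM}{\widehat{M}}
\newcommand{\TW}{\widehat{W}}
\newcommand{\LL}{\mathfrak{L}}

\title{The Space Of Knots Determines A Simply Connected Four-Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed simply connected smooth $4$-manifold. We compute the second homotopy group of the space $\Emb(S^1,M)$ of knots in $M$, and show that the action of the fundamental group on it remembers the intersection form of $M$. A triple commutator for this action is a multiple of Budney's generator for long knots in $\mathbb{R}^4$, and the coefficient is an explicit polynomial in intersection numbers. Together with a theorem of Knudsen and Kupers, this shows that the homotopy type of the space of knots is a complete homeomorphism invariant of such manifolds. Its Postnikov $2$-type is already enough.
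\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The embedding calculus of Goodwillie, Klein and Weiss \cite{GK,GW} describes the knots in a manifold of dimension at least four in terms of configuration spaces. Sinha \cite{sinha} put this description into cosimplicial form. In the present paper we use his model to find out exactly how much the space $\Emb(S^1,M)$ of smooth embeddings knows about a closed simply connected $4$-manifold $M$.

This question goes back to Viro \cite{viro}, who asked whether the space of knots can see the smooth structure. Most of the later work gives upper bounds. Arone and Szymik \cite{AS} showed that its quadratic approximation does not depend on the smooth structure. Moriya \cite{moriya} built a spectral sequence for its cohomology whose $E_2$-page is determined, over a field, by the ring $H^*(M)$. Knudsen and Kupers \cite{KK} proved that homeomorphic compact simply connected $4$-manifolds have equivalent spaces of knots.

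The known lower bound is far weaker. The group $\pi_1\Emb(S^1,M)$ is $H_2(M;\ZZ)$, by Moriya \cite{moriya} under a condition on the intersection form and by Kosanovi\'c \cite{kosanovic} in general. This recovers the second Betti number and nothing else. Our main theorem closes the gap between the two bounds.

\begin{thm}\label{Tmain}
Let $M$ and $M'$ be closed smooth $4$-manifolds, with $M$ simply connected. The following are equivalent.
\begin{enumerate}
\item $M$ and $M'$ are homeomorphic.
\item $\Emb(S^1,M)$ and $\Emb(S^1,M')$ are weakly homotopy equivalent.
\item $\Emb(S^1,M')$ is connected, and there are isomorphisms
\[
\begin{split}
\phi&:\pi_1\Emb(S^1,M)\to\pi_1\Emb(S^1,M'),\\
\psi&:\pi_2\Emb(S^1,M)\otimes\QQ\to\pi_2\Emb(S^1,M')\otimes\QQ
\end{split}
\]
such that $\psi(ax)=\phi(a)\psi(x)$ for all $a$ and $x$.
\end{enumerate}
Moreover, every $\phi$ as in \textup{(3)}, regarded as a map $H_2(M;\ZZ)\to H_2(M';\ZZ)$, is induced by a homeomorphism $M\to M'$.
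\end{thm}

The implication (1)$\Rightarrow$(2) is the theorem of Knudsen and Kupers. What is new is the converse, together with the last assertion. We deduce them from a computation of $\pi_2$, for which we need some notation.

In the rest of the paper, $M$ is closed, simply connected, oriented, smooth and of dimension $4$. Put $L=H_2(M;\ZZ)$, let $r$ be its rank, and write $a\cdot b$ for the intersection number. Let $\Gamma(L)\subset L\otimes L$ be the group of symmetric tensors. For $a,b,c\in L$ we set $[b,c]=b\otimes c+c\otimes b$, and we define $\iota_a:\Gamma(L)\to L$ by restricting the map $x\otimes y\mapsto (a\cdot x)y$. Let $\omega\in\Gamma(L)$ be the inverse of the intersection form. Thus
\begin{equation}\label{Eiota}
\iota_a[b,c]=(a\cdot b)c+(a\cdot c)b,\qquad \iota_a\omega=a .
\end{equation}
For $a\in L=\pi_1\Emb(S^1,M)$, we denote by $\nabla_a$ the endomorphism $x\mapsto ax-x$ of $\pi_2\Emb(S^1,M)$.

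\begin{thm}\label{Tpi2}
The group $A=\pi_2\Emb(S^1,M)$ is free abelian of rank $(r^2+5r+2)/2$. It has a filtration $A=A^0\supset A^1\supset A^2\supset A^3\supset A^4=0$ with the following properties.
\begin{enumerate}
\item There are isomorphisms
\[
A^0/A^1\cong L,\qquad A^1/A^2\cong\Gamma(L),\qquad A^2/A^3\cong L,\qquad A^3\cong\ZZ .
\]
The subgroup $A^3$ is the isomorphic image of $\pi_2$ of the space of long knots in a small ball.
\item We have $\nabla_aA^p\subset A^{p+1}$. If $r\geq2$, the isomorphisms in \textup{(1)} can be chosen so that the maps $L\to\Gamma(L)\to L\to\ZZ$ induced by $\nabla_a$ are
\[
c\longmapsto [a,c]+(a\cdot c)\,\omega,\qquad z\longmapsto\iota_az,\qquad b\longmapsto a\cdot b .
\]
\end{enumerate}
\end{thm}

For $M=S^4$ we recover Budney's result that $\pi_2\Emb(S^1,S^4)\cong\ZZ$ is generated by a family of long knots \cite{budney}. We know of no earlier computation of this group for any other closed simply connected $4$-manifold. Let $\kappa$ be the generator of $A^3$ which corresponds to $1\in\ZZ$. Composing the three maps of Theorem \ref{Tpi2}(2) and using \eqref{Eiota}, we obtain the following formula.

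\begin{cor}\label{Ctriple}
Suppose $r\geq2$. Let $a,b,c\in L$, and let $x\in A$ have image $e\in L=A^0/A^1$. Then
\[
\nabla_a\nabla_b\nabla_c\,x=\bigl\{(a\cdot b)(c\cdot e)+(a\cdot c)(b\cdot e)+(a\cdot e)(b\cdot c)\bigr\}\,\kappa .
\]
In particular $\nabla_a^3x=3(a\cdot a)(a\cdot e)\,\kappa$, and $\nabla_a^3=0$ if and only if $a\cdot a=0$.
\end{cor}

This effect is due to knotting. On $\pi_2$ of the space of immersions, any product of two of the operators $\nabla_a$ vanishes, and the rational module depends only on $r$ (Proposition \ref{Pimm}). The subgroup $A^2\cong\ZZ^{r+1}$ dies in the space of immersions. So the question of Arone and Szymik, whether the inclusion into immersions can have a kernel on $\pi_1$, has a positive answer on $\pi_2$, and local knots account for only rank one of the kernel.

Here is the intuition behind the proof. An element $a$ of the fundamental group is represented by swinging a short piece of the knot around a $2$-sphere. Suppose we do this to one piece while another piece, further along the knot, moves in some family. The two motions commute unless the pieces collide, so their commutator is measured by an intersection number in a configuration space with one more point. Each application of $\nabla_a$ therefore takes us one stage up the Taylor tower. After three steps only local linking is left, and we arrive at Budney's class.

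Section \ref{Sprelim} reduces knots to arcs and recalls Sinha's model. Section \ref{Swhitehead} turns the above intuition into a formula. Section \ref{Sss} computes the homotopy spectral sequence in total degrees $\leq2$. The calculation with Whitehead products in configuration spaces follows the method of Scannell and Sinha \cite{SS} for Euclidean space, which Budney and Gabai \cite{BG} used for $S^1\times S^3$. The theorems are proved in Section \ref{Sproof}, and Section \ref{Sexample} contains examples. We do not treat manifolds with non-trivial fundamental group or of higher dimension.

\section{Preliminaries}\label{Sprelim}

\subsection{Notations and terminologies}\label{SSnt}
\begin{itemize}
\item We fix a Riemannian metric on $M$. The unit tangent sphere bundle of a manifold $Y$ is denoted by $\widehat{Y}$.
\item For a simply connected space $Y$, let $\LL(Y)=\pi_*(\Omega Y)\otimes\QQ$ be its homotopy Lie algebra. A class in $\pi_{k+1}(Y)$ has degree $k$. The bracket is the Whitehead product up to a sign depending only on the degrees, and it satisfies
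\[
[x,y]=-(-1)^{|x||y|}[y,x],\qquad [x,[y,z]]=[[x,y],z]+(-1)^{|x||y|}[y,[x,z]].
\]
\item $W$ is the complement in $M$ of an open disk. It is homotopy equivalent to a wedge of $r$ two-spheres, so $\pi_2(W)=L$ and $\LL(W)$ is free on $L\otimes\QQ$. We identify $\pi_3(W)$ with $\Gamma(L)$ so that the bracket of $b$ and $c$ is the tensor $[b,c]$. The kernel of $\pi_3(W)\to\pi_3(M)$ is generated by the attaching map of the top cell, which is $\pm\omega$ \cite{milnor}.
\item $F$ is the space of embedded arcs in $W$ with fixed endpoints on $\partial W$ and fixed tangent vectors there. Its base point is an unknotted arc close to the boundary. We let $B\subset W$ be a half-ball which is a neighborhood of this arc.
\end{itemize}

We shall use the following standard fact twice. Let $P\to P'$ be a fibration, let $u\in\pi_1(P)$ and $w\in\pi_2(P)$, and suppose that the composite $S^1\vee S^2\to P\to P'$ has been extended over $S^1\times S^2$. The obstruction to lifting this extension, relative to $S^1\vee S^2$, lies in $\pi_2$ of the fiber. Its image in $\pi_2(P)$ is the class of the attaching map of the top cell, which is $uw-w$ up to a universal sign.

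\subsection{Knots and arcs}
Evaluation of the position and direction at a fixed point of $S^1$ gives a homotopy fiber sequence
\begin{equation}\label{Efib}
F\longrightarrow\Emb(S^1,M)\longrightarrow\TM ,
\end{equation}
see for example \cite[Section 2]{moriya}. The base $\TM$ is simply connected, and $\pi_2(\TM)=L$.

\begin{lem}\label{Larcs}
The map $\pi_1(F)\to\pi_1\Emb(S^1,M)$ is an isomorphism, and the sequence
\[
0\longrightarrow\pi_2(F)\longrightarrow\pi_2\Emb(S^1,M)\longrightarrow L\longrightarrow0
\]
is exact.
\end{lem}
\begin{proof}
Let $V$ be the space of orthonormal pairs $(v,v')$ of tangent vectors of $M$. For small $\epsilon>0$, the circles
\[
\theta\mapsto\exp\bigl(\epsilon\sin\theta\,v+\epsilon(1-\cos\theta)\,v'\bigr)
\]
define a map $V\to\Emb(S^1,M)$ over $\TM$. The projection $V\to\TM$ is the sphere bundle of an oriented vector bundle of rank $3$, so it is onto on $\pi_2$. It is also onto on $\pi_3$, since the boundary map $\pi_3(\TM)\to\pi_2(S^2)=\ZZ$ is evaluation of the Euler class, which is $2$-torsion. Hence $\Emb(S^1,M)\to\TM$ is onto on $\pi_2$ and $\pi_3$. The lemma follows from the exact sequence of \eqref{Efib}.
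\end{proof}

\subsection{Embedding calculus and Sinha's cosimplicial model}\label{SSsinha}
The following is proved in \cite{sinha}, using \cite{GK,GW}.

\begin{thm}[Sinha]\label{Tsinha}
There is a cosimplicial space $X^\bullet$ with the following properties.
\begin{enumerate}
\item $X^p$ is a compactification of, and is homotopy equivalent to, the space of $p$ distinct ordered points in the interior of $W$, each carrying a unit tangent vector.
\item The codegeneracies forget a point. For $1\leq i\leq p$, the coface $d^i:X^p\to X^{p+1}$ doubles the $i$-th point in the direction of its vector and gives that vector to both copies. The cofaces $d^0$ and $d^{p+1}$ add a fixed point on the boundary, as the first and the last point respectively.
\item The tower of partial homotopy totalizations of $X^\bullet$ is the Taylor tower of $F$, and its limit is weakly equivalent to $F$.
\end{enumerate}
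\end{thm}

All the spaces $X^p$ are simply connected. The base arc gives a point of the homotopy totalization. After replacing $X^\bullet$ by a weakly equivalent object, we may therefore assume that it is pointed and fibrant and that $X^0$ is a point. We identify $F$ with $\Tot X^\bullet$. The first stage $\Tot_1=\Omega X^1\simeq\Omega\TW$ is the space of immersed arcs.

The fiber of $\Tot_p\to\Tot_{p-1}$ is the $p$-fold loop space of the normalization of $X^p$. The tower has a spectral sequence \cite[Chapter X]{BKbook} with
\[
E_1^{p,q}=\bigcap_j\mathrm{Ker}\bigl(s^j:\pi_qX^p\to\pi_qX^{p-1}\bigr),\qquad d_m:E_m^{p,q}\to E_m^{p+m,\,q+m-1},
\]
and $d_1=\sum(-1)^id^i$. Like the Taylor tower, it is natural for embeddings of $W$ into other punctured $4$-manifolds which are the identity on $B$. It converges to $\pi_{q-p}(F)$, because of the vanishing line in Lemma \ref{LE1} below. We put
\[
\Phi^p=\mathrm{Ker}\bigl(\pi_2(F)\to\pi_2(\Tot_{p-1})\bigr),
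\]
so that $\Phi^1=\pi_2(F)$ and $\Phi^p/\Phi^{p+1}=E_\infty^{p,p+2}$.

\section{The fundamental group of a totalization}\label{Swhitehead}

The next lemma is a case of the Whitehead product pairing of Bousfield and Kan \cite{BK}. We include a proof, since we need it for classes in the fundamental group.

\begin{lem}\label{Lpairing}
Let $u\in\pi_1(F)$ have image $\bar u\in\pi_1(\Tot_1)=\pi_2(X^1)$. Let $w\in\Phi^p$, with $p\geq1$, be represented by $\bar w\in E_1^{p,p+2}$. Then $uw-w$ belongs to $\Phi^{p+1}$ and is represented by
\[
\pm\bigl[\,d^{p+1}\cdots d^3d^2\,\bar u,\ d^0\bar w\,\bigr]\in\pi_{p+3}(X^{p+1}).
\]
The sign depends only on $p$.
\end{lem}
\begin{proof}
We write $\Delta^n=\{0\leq\theta_1\leq\dots\leq\theta_n\leq1\}$. The cofaces repeat a coordinate, put $0$ in front, or put $1$ at the end, and the codegeneracies forget a coordinate. Represent $u$ and $w$ by cosimplicial families
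\[
U_n:S^1\times\Delta^n\to X^n,\qquad V_n:S^2\times\Delta^n\to X^n ,
\]
where $V_n$ is constant at the base point for $n<p$. The map $U_0$ is constant as well. The maps $U_1$ and $V_p$ define $\bar u$ and $\bar w$.

A non-decreasing self-map of $[0,1]$ which fixes the endpoints acts coordinatewise on $\Delta^\bullet$. This action is by a cosimplicial map, cosimplicially homotopic to the identity. So we may replace $U$ and $V$ by the families $U'$ and $V'$ obtained by precomposing with $\theta\mapsto\min(2\theta,1)$ and with $\theta\mapsto\max(2\theta-1,0)$ respectively. On the part of $\Delta^n$ where $\theta_k\leq1/2\leq\theta_{k+1}$, we have
\[
\begin{split}
U'_n(x,\theta)&=d^{\,n}\cdots d^{\,k+1}\,U_k(x;2\theta_1,\dots,2\theta_k),\\
V'_n(y,\theta)&=(d^0)^k\,V_{n-k}(y;2\theta_{k+1}-1,\dots,2\theta_n-1).
\end{split}
\]
Hence $U'_n(-,\theta)$ is constant if $k=0$, and $V'_n(-,\theta)$ is constant if $n-k<p$.

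Whenever one of these two maps is constant, the wedge $U'_n(-,\theta)\vee V'_n(-,\theta)$ extends canonically over $S^1\times S^2$, by projecting to the other factor. For $n\leq p$ this applies to every $\theta\in\Delta^n$, and the extensions commute with cofaces and codegeneracies. We obtain an extension $S^1\times S^2\to\Tot_p$, so $uw-w\in\Phi^{p+1}$.

By Subsection \ref{SSnt}, the class $uw-w$ is represented up to sign by the obstruction to lifting this extension to $\Tot_{p+1}$. The obstruction lies in $E_1^{p+1,p+3}\subset\pi_{p+3}(X^{p+1})$. As an element of the larger group, it is the obstruction to extending the given data to a map $S^1\times S^2\times\Delta^{p+1}\to X^{p+1}$. The canonical extension is defined outside the interior of the region
\[
\{\theta_1\leq1/2\leq\theta_2\}\cong\Delta^1\times\Delta^p .
\]
On this region $U'_{p+1}$ depends only on $S^1\times\Delta^1$, and it represents $d^{p+1}\cdots d^2\bar u$. Likewise $V'_{p+1}$ depends only on $S^2\times\Delta^p$, and it represents $d^0\bar w$. What remains is to extend the wedge of these two maps over the product $S^2\times S^{p+2}$. The obstruction to doing so is their Whitehead product.
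\end{proof}

\section{The spectral sequence in low degrees}\label{Sss}

\subsection{Brackets in configuration spaces}
\begin{defi}\label{Dclasses}
\begin{itemize}
\item The map $X^p\to W^p$ identifies $\pi_2(X^p)$ with $L^{\oplus p}$. For $a\in L$, we let $a^i$ be the copy of $a$ in the $i$-th summand. It is represented by moving the $i$-th point over a sphere while the other points stay fixed.
\item Trivialize the tangent bundle over $B$. The group $\pi_3$ of the space of $p$ points with vectors in $B$ is free abelian. It has a basis $\{t_{ij}=t_{ji},\ \tau_i\}$, dual to the maps to $S^3$ given by the direction from the $i$-th to the $j$-th point and by the vector at the $i$-th point. Here $t_{ij}=t_{ji}$ because the antipodal map of $S^3$ has degree one. We use the same symbols for the images of these classes in $\pi_3(X^p)$.
\end{itemize}
\end{defi}

In $\LL(X^p)$ the classes $a^i$ have degree $1$, and $t_{ij}$ and $\tau_i$ have degree $2$. The coface $d^0$ raises all indices by one, and $d^{p+1}$ leaves them unchanged. Apart from the shift of the later indices, the coface $d^i$ with $1\leq i\leq p$ acts by
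\begin{equation}\label{Ecoface}
a^i\mapsto a^i+a^{i+1},\qquad t_{ij}\mapsto t_{ij}+t_{i+1,j},\qquad \tau_i\mapsto\tau_i+\tau_{i+1}+t_{i,i+1}.
\end{equation}
These formulas can be checked by composing with the maps to $W$ and to $S^3$ used in Definition \ref{Dclasses}.

\begin{lem}\label{Lrelations}
For a suitable orientation of $S^3$, the following hold in $\LL(X^p)$, where $i,j,k$ are distinct.
\begin{enumerate}
\item $\tau_i$ is central.
\item $[a^i,b^j]=(a\cdot b)\,t_{ij}$.
\item $[a^k,t_{ij}]=0$.
\item $[t_{12},a^1+a^2]=0$ for $p=2$, and $[t_{12}+t_{13},t_{23}]=0$ for $p=3$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) A bracket with $\tau_i$ vanishes when the vectors are forgotten. It therefore comes from $\pi_q((S^3)^p)\otimes\QQ$ with $q\geq4$, which is zero.

(2) Represent $a$ and $b$ by transverse spheres in $W$ which avoid the other points and each other's base points, and lift them to $\TW$. Letting the $i$-th and $j$-th points move independently gives a map to $X^p$, defined on $S^2\times S^2$ minus the intersection points. The Whitehead product is thus the sum of the small $3$-spheres around these points. Each of them represents $t_{ij}$ times the local intersection sign, up to one universal sign. We absorb that sign in the orientation of $S^3$, which does not affect \eqref{Ecoface}.

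(3) The $k$-th point can move outside a ball containing the $i$-th and $j$-th points. This extends the wedge of the two classes over $S^2\times S^3$.

(4) Apply $d^1$ to the relation $[\tau_1,a^1]=0$ in $\LL(X^1)$, and $d^2$ to the relation $[t_{12},\tau_2]=0$ in $\LL(X^2)$. Then use (1).
\end{proof}

For $z=[b,c]$, put $z^i=[b^i,c^i]$, and extend this linearly to $z\in\Gamma(L)\otimes\QQ$. By the Jacobi identity and Lemma \ref{Lrelations}(2), we have
\[
[a^i,[b^j,c^j]]=(a\cdot b)[t_{ij},c^j]+(a\cdot c)[t_{ij},b^j]\qquad (i\neq j).
\]
In view of \eqref{Eiota}, this says
\begin{equation}\label{Ekey1}
[a^i,z^j]=[t_{ij},(\iota_az)^j]\qquad(i\neq j).
\end{equation}
In the same way, Lemma \ref{Lrelations}(2) and (3) give
\begin{equation}\label{Ekey2}
[a^i,[t_{jk},b^k]]=(a\cdot b)[t_{jk},t_{ik}]\qquad(i,j,k\text{ distinct}).
\end{equation}

\subsection{The first page}
Let $\eta$ be the generator of $\pi_4(S^3)$.

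\begin{lem}\label{LE1}
We have $E_1^{0,q}=0$, $E_1^{1,q}=\pi_q(\TW)$, and $E_1^{p,q}=0$ if $p\geq2$ and $q<2p-1$. All terms with $q-p\leq2$ vanish, except for the following.
\[
\begin{array}{ll}
E_1^{1,2}=L, & E_1^{1,3}\cong\Gamma(L)\oplus\ZZ\,\tau_1,\\[1mm]
E_1^{2,3}=\ZZ\,t_{12},\qquad & E_1^{2,4}=\ZZ/2\,(t_{12}\circ\eta)\oplus\{[t_{12},b^2]\mid b\in L\}\cong\ZZ/2\oplus L,\\[1mm]
& E_1^{3,5}=\ZZ\,[t_{23},t_{13}].
\end{array}
\]
Moreover, $E_1^{1,4}\otimes\QQ$ is spanned by the brackets $[a^1,[b^1,c^1]]$, and $E_1^{2,5}\otimes\QQ$ is spanned by the brackets $[[t_{12},a^2],b^2]$.
\end{lem}
\begin{proof}
The manifold $W$ has a nowhere vanishing vector field, so $\pi_q(\TW)\cong\pi_q(W)\oplus\pi_q(S^3)$. This gives the claims for $p=1$.

Let $p\geq2$. Forgetting the last point is a fibration with a section \cite{FN}. Its fiber is the sphere bundle over
\[
W-\{p-1\text{ points}\}\simeq W\vee S^3_1\vee\dots\vee S^3_{p-1},
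\]
where $S^3_i$ represents $t_{ip}$. The vector field splits the homotopy groups of this fiber into those of the wedge and those of $S^3$. Forgetting the $i$-th point, for $i<p$, is the identity on the second summand and collapses $S^3_i$ in the first.

By Hilton's theorem \cite{hilton}, $E_1^{p,q}$ is therefore the sum of the groups $\pi_q$ of the spheres indexed by those basic products which involve every $S^3_i$. Such a sphere has dimension at least $2p-1$. For $p=2$, the products of dimension at most $4$ are $t_{12}$ and the $[t_{12},b^2]$ with $b$ in a basis of $L$. For $p=3$, the only one of dimension $5$ is $[t_{23},t_{13}]$, up to sign. Finally, $[t_{12},t_{12}]=0$ in $\LL(X^2)$ because $t_{12}$ has even degree, which gives the claim on $E_1^{2,5}$.
\end{proof}

\subsection{Differentials}
\begin{lem}\label{Ld1}
\begin{enumerate}
\item $d_1\tau_1=-t_{12}$.
\item The image of $d_1:E_1^{1,4}\to E_1^{2,4}$ is $\ZZ/2\,(t_{12}\circ\eta)$.
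\item $d_1:E_1^{2,5}\to E_1^{3,5}$ is zero.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By \eqref{Ecoface}, $d_1\tau_1=\tau_2-(\tau_1+\tau_2+t_{12})+\tau_1=-t_{12}$.

(2) Since $\eta$ is a suspension, precomposition with it is additive. So $d_1(\tau_1\circ\eta)=t_{12}\circ\eta$. It remains to show that $d_1$ vanishes rationally. Let $z=[b,c]$ and $x=[a^1,z^1]$. By Lemma \ref{Lrelations}(2), we have $d^1z^1=z^1+z^2+2(b\cdot c)t_{12}$. By Lemma \ref{Lrelations}(4), it follows that $d^1x=[a^1+a^2,z^1+z^2]$. As $d^0x=[a^2,z^2]$ and $d^2x=[a^1,z^1]$, formula \eqref{Ekey1} gives
\[
d_1x=-[a^1,z^2]-[a^2,z^1]=-\bigl[t_{12},(\iota_az)^1+(\iota_az)^2\bigr].
\]
This is zero by Lemma \ref{Lrelations}(4).

(3) The target is torsion free, so we may compute rationally. For $x=[[t_{12},a^2],b^2]$, we have
\[
\begin{split}
d^0x&=[[t_{23},a^3],b^3],\qquad d^1x=[[t_{13}+t_{23},a^3],b^3],\qquad d^3x=[[t_{12},a^2],b^2],\\
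d^2x&=[[t_{12}+t_{13},a^2+a^3],b^2+b^3]=\bigl[[t_{12},a^2]+[t_{13},a^3],\,b^2+b^3\bigr],
\end{split}
\]
where the last equality uses Lemma \ref{Lrelations}(3). Hence, by \eqref{Ekey2},
\[
d_1x=[[t_{12},a^2],b^3]+[[t_{13},a^3],b^2]=(a\cdot b)\,[t_{12}+t_{13},t_{23}].
\]
This is zero by Lemma \ref{Lrelations}(4).
\end{proof}

In particular $E_2^{3,5}=E_1^{3,5}\cong\ZZ$. Only one higher differential can affect total degree $2$. We rule it out by a symmetry which exists after stabilization.

\begin{lem}\label{Ld2}
The differential $d_2:E_2^{1,4}\to E_2^{3,5}$ is zero.
\end{lem}
\begin{proof}
Put $M^+=M\#(S^2\times S^2)\#(S^2\times S^2)$, and let $W^+$ be the corresponding punctured manifold. We regard $W^+$ as a boundary connected sum of $W$ and another manifold, formed away from $B$. The inclusion $W\subset W^+$ induces an isomorphism on $E_2^{3,5}$. By naturality, it suffices to prove the lemma for $W^+$.

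Wall \cite{wall} proved that if $Y$ is a closed simply connected smooth $4$-manifold with indefinite intersection form, then every automorphism of the form of $Y\#(S^2\times S^2)$ is induced by a diffeomorphism. Applying this to $Y=M\#(S^2\times S^2)$, we find an orientation preserving diffeomorphism $g$ of $M^+$ which acts as $-1$ on $H_2(M^+;\ZZ)$. After an isotopy, $g$ is the identity on a disk containing both $B$ and the removed disk. It then acts on the spectral sequence of $W^+$.

By Lemma \ref{LE1}, $g$ acts as $(-1)^3=-1$ on $E_2^{1,4}\otimes\QQ$. It acts as the identity on $E_2^{3,5}$, whose generator is supported in $B$. Hence $d_2$ is rationally zero, and so it is zero since its target is $\ZZ$.
\end{proof}

\begin{prop}\label{Parcs}
The space $F$ is connected, and $\pi_1(F)\to\pi_2(W)=L$ is an isomorphism. We have $\Phi^4=0$, and there are isomorphisms
\[
\Phi^1/\Phi^2\cong\pi_3(W)=\Gamma(L),\qquad \Phi^2/\Phi^3\cong L,\qquad \Phi^3\cong\ZZ .
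\]
The first is induced by $F\to\Omega W$. Under the second, $b\in L$ corresponds to $[t_{12},b^2]$. Under the third, $1$ corresponds to $[t_{23},t_{13}]$.
\end{prop}
\begin{proof}
By Lemma \ref{Ld1}(1), $E_2^{2,3}=0$, and $E_2^{1,3}$ projects isomorphically onto $\pi_3(W)$. By Lemma \ref{Ld1}(2) and $E_1^{3,4}=0$, we have $E_2^{2,4}\cong L$. The second page thus vanishes in total degree $0$, and in total degree $1$ its only term is $E_2^{1,2}=L$. So no higher differential leaves a term of total degree $\leq2$.

As the column $p=0$ is zero, the only higher differential that could arrive in such a term is the one of Lemma \ref{Ld2}. Hence $E_2=E_\infty$ in total degrees $\leq2$.
\end{proof}

\section{Proofs of Theorems \ref{Tpi2} and \ref{Tmain}}\label{Sproof}

By Lemma \ref{Larcs} and Proposition \ref{Parcs}, $\Emb(S^1,M)$ is connected and its fundamental group is $L$. The isomorphism is induced by the map to the free loop space $\Map(S^1,M)$. This reproves the result of Moriya and Kosanovi\'c quoted in the Introduction.

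\begin{proof}[Proof of Theorem \ref{Tpi2}]
Put $A^0=A$ and $A^p=\Phi^p$ for $p\geq1$, using Lemma \ref{Larcs}. That lemma and Proposition \ref{Parcs} give the four isomorphisms in (1). The quotients are free abelian, of ranks $r$, $r(r+1)/2$, $r$ and $1$, so $A$ is free of the stated rank.

The space of arcs in $B$ is the space $F$ for the manifold $S^4$. Its second homotopy group is therefore its term $E_\infty^{3,5}$. By naturality, this maps isomorphically onto $A^3$. We have proved (1).

We turn to (2). Since $\TM$ is simply connected, $\nabla_aA^0\subset A^1$. For $p\geq1$, Lemma \ref{Lpairing} gives $\nabla_aA^p\subset A^{p+1}$, and it computes the induced maps. Their targets are torsion free, so we may compute rationally.

Let $w\in A^1$ have image $z\in\Gamma(L)$. Then $\bar w$ is $z^1$ plus a multiple of the central element $\tau_1$. By Lemma \ref{Lpairing} and \eqref{Ekey1}, $\nabla_aw$ is represented by
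\[
\pm[a^1,z^2]=\pm[t_{12},(\iota_az)^2].
\]
Next let $w\in A^2$ have image $b\in L$. By Lemma \ref{Lpairing} and \eqref{Ekey2}, $\nabla_aw$ is represented by
\[
\pm[a^1,[t_{23},b^3]]=\pm(a\cdot b)[t_{23},t_{13}].
\]
This proves the second and third formulas, up to signs which do not depend on the arguments.

For the first formula, we map \eqref{Efib} to the fibration $\Omega M\to\Map(S^1,M)\to M$. Let $x\in A$ have image $c\in L$. Its image in $\pi_2\Map(S^1,M)$ is the sum of the sphere $c$ of constant loops and a class from $\pi_2(\Omega M)$. The group $\pi_1(\Omega M)$ acts trivially on the second summand.

For the first summand, consider the map $S^1\vee S^2\to\Map(S^1,M)$ given by $a$ and $c$. Extend its projection to $M$ over $S^1\times S^2$ by composing $c$ with the second projection. By adjunction, the obstruction to lifting this extension is the obstruction to extending $a\vee c:S^2\vee S^2\to M$ over $S^2\times S^2$. So the image of $\nabla_ax$ in $\pi_2(\Omega M)=\pi_3(M)$ is $\epsilon[a,c]$ for a universal sign $\epsilon$.

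The kernel of $\Gamma(L)\to\pi_3(M)$ is generated by $\omega$. Hence the class of $\nabla_ax$ in $A^1/A^2=\Gamma(L)$ has the form
\[
\epsilon\bigl([a,c]+\mu(a,c)\,\omega\bigr),\qquad \mu(a,c)\in\ZZ .
\]
We determine $\mu$ from the fact that the fundamental group is abelian. By \eqref{Eiota} and the second formula, the equality $\nabla_a\nabla_bx=\nabla_b\nabla_ax$ reads, in $A^2/A^3=L$,
\[
(a\cdot b)c+(a\cdot c)b+\mu(b,c)\,a=(a\cdot b)c+(b\cdot c)a+\mu(a,c)\,b .
\]
Suppose $r\geq2$. Given $a\neq0$, choose $b$ linearly independent of $a$. Comparing the coefficients of $b$, we find $\mu(a,c)=a\cdot c$. For $a=0$ this is trivial.

Finally, we remove the three signs by changing the signs of the isomorphisms for $A^1/A^2$, $A^2/A^3$ and $A^3$, in this order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tmain}]
The implication (1)$\Rightarrow$(2) is \cite[Theorem A]{KK}, and (2)$\Rightarrow$(3) is clear. Assume (3). Every loop in $M'$ is homotopic to a knot, so all loops in $M'$ are freely homotopic to each other. Thus $M'$ is connected and simply connected. Orient it, and put $L'=H_2(M';\ZZ)$. Let $Q(a)=a\cdot a$ and $Q'(a)=\phi(a)\cdot\phi(a)$, both regarded as quadratic forms on $L$.

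We claim that $Q'=\pm Q$. If $r\leq1$, this holds because both forms are unimodular. Suppose $r\geq2$. Let $\mathcal{C}$ be the rational vector space spanned by the functions
\[
L\longrightarrow\QQ,\qquad a\longmapsto\lambda(\nabla_a^3x)\qquad\bigl(x\in A\otimes\QQ,\ \lambda\in\Hom(A,\QQ)\bigr).
\]
It is defined purely in terms of the module $A\otimes\QQ$. By Corollary \ref{Ctriple}, and because $\kappa$ has infinite order, $\mathcal{C}$ consists of the functions $a\mapsto Q(a)(a\cdot e)$ with $e\in L\otimes\QQ$. Since the intersection form is non-degenerate, this means
\[
\mathcal{C}=Q\cdot\Hom(L,\QQ).
\]
The pair $(\phi,\psi)$ identifies $\mathcal{C}$ with the corresponding space for $M'$. Therefore
\[
Q\cdot\Hom(L,\QQ)=Q'\cdot\Hom(L,\QQ)
\]
as spaces of cubic polynomials on $L$.

Because $r\geq2$, the linear forms have no common factor. So the greatest common divisor of the left hand side is $Q$, and that of the right hand side is $Q'$. Hence $Q'=\nu Q$ for some $\nu\in\QQ^\times$. Both bilinear forms are unimodular, so $\nu^r=\pm1$ and $\nu=\pm1$. This proves the claim.

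After reversing the orientation of $M'$ if necessary, $\phi:L\to L'$ is an isometry. Freedman's classification \cite{freedman}, in the form of \cite[Theorem 10.1]{FQ}, says that an isometry between the forms of two closed simply connected $4$-manifolds with the same Kirby--Siebenmann invariant is induced by a homeomorphism. Both invariants vanish here, as $M$ and $M'$ are smooth. This proves (1) and the last assertion.
\end{proof}

\section{Examples}\label{Sexample}

\subsection{The case of second Betti number two}
For each of the manifolds
\[
\CP^2\#\CP^2,\qquad S^2\times S^2,\qquad \CP^2\#\overline{\CP}{}^2,
\]
Theorem \ref{Tpi2} gives $\pi_1\Emb(S^1,M)\cong\ZZ^2$ and $\pi_2\Emb(S^1,M)\cong\ZZ^8$. To tell the three spaces apart, consider the subgroup of $\pi_1$ generated by the elements $a$ with $\nabla_a^3=0$. By Corollary \ref{Ctriple}, it is generated by the classes of square zero. It is trivial in the first case, the whole group in the second, and of index two in the third.

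\subsection{Comparison with immersions}
\begin{prop}\label{Pimm}
The group $\pi_1\Imm(S^1,M)$ is $L$. On $\pi_2\Imm(S^1,M)$ we have $\nabla_a\nabla_b=0$, and the pair $(\pi_1,\pi_2\otimes\QQ)$ with its action depends only on $r$. The kernel of $\pi_2\Emb(S^1,M)\to\pi_2\Imm(S^1,M)$ contains $A^2\cong\ZZ^{r+1}$.
\end{prop}
\begin{proof}
By the Smale--Hirsch theorem, $\Imm(S^1,M)$ is weakly equivalent to $\Map(S^1,\TM)$. So its fundamental group is $L$, and its second homotopy group is $L\oplus\pi_3(\TM)$. As in the proof of Theorem \ref{Tpi2}, $\nabla_a$ vanishes on the second summand and sends $c\in L$ to $\pm[a,c]\in\pi_3(\TM)$. Hence $\nabla_a\nabla_b=0$.

The Euler number $r+2$ of $M$ is non-zero. By the Gysin sequence, $H_3(\TM;\QQ)$ and $H_4(\TM;\QQ)$ vanish. Whitehead's exact sequence then shows that the bracket identifies $\pi_3(\TM)\otimes\QQ$ with $\Gamma(L)\otimes\QQ$. The resulting description of the module does not involve the intersection form.

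Finally, $A^2$ maps to zero in $\pi_2$ of the space $\Tot_1$ of immersed arcs. It therefore maps to zero in $\pi_2\Imm(S^1,M)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} G.~Arone and M.~Szymik, \emph{Spaces of knotted circles and exotic smooth structures}, Canad. J. Math. 74 (2022), 1--23.

\bibitem{BKbook} A.~K.~Bousfield and D.~M.~Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem{BK} A.~K.~Bousfield and D.~M.~Kan, \emph{A second quadrant homotopy spectral sequence}, Trans. Amer. Math. Soc. 177 (1973), 305--318.

\bibitem{budney} R.~Budney, \emph{A family of embedding spaces}, Geom. Topol. Monogr. 13 (2008), 41--83.

\bibitem{BG} R.~Budney and D.~Gabai, \emph{Knotted 3-balls in $S^4$}, arXiv:1912.09029.

\bibitem{FN} E.~Fadell and L.~Neuwirth, \emph{Configuration spaces}, Math. Scand. 10 (1962), 111--118.

\bibitem{freedman} M.~H.~Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982), 357--453.

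\bibitem{FQ} M.~H.~Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem{GK} T.~G.~Goodwillie and J.~R.~Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. 8 (2015), 651--674.

\bibitem{GW} T.~G.~Goodwillie and M.~Weiss, \emph{Embeddings from the point of view of immersion theory, Part II}, Geom. Topol. 3 (1999), 103--118.

\bibitem{hilton} P.~J.~Hilton, \emph{On the homotopy groups of the union of spheres}, J. London Math. Soc. 30 (1955), 154--172.

\bibitem{KK} B.~Knudsen and A.~Kupers, \emph{Embedding calculus and smooth structures}, Geom. Topol. 28 (2024), 353--392.

\bibitem{kosanovic} D.~Kosanovi\'c, \emph{On homotopy groups of spaces of embeddings of an arc or a circle: the Dax invariant}, Trans. Amer. Math. Soc. 377 (2024).

\bibitem{milnor} J.~Milnor, \emph{On simply connected 4-manifolds}, Symposium Internacional de Topolog\'ia Algebraica, Mexico City, 1958, 122--128.

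\bibitem{moriya} S.~Moriya, \emph{Models for knot spaces and Atiyah duality}, Algebr. Geom. Topol. 24 (2024).

\bibitem{SS} K.~P.~Scannell and D.~P.~Sinha, \emph{A one-dimensional embedding complex}, J. Pure Appl. Algebra 170 (2002), 93--107.

\bibitem{sinha} D.~P.~Sinha, \emph{The topology of spaces of knots: cosimplicial models}, Amer. J. Math. 131 (2009), 945--980.

\bibitem{viro} O.~Viro, \emph{Space of smooth 1-knots in a 4-manifold: is its algebraic topology sensitive to smooth structures?}, Arnold Math. J. 1 (2015), 83--89.

\bibitem{wall} C.~T.~C.~Wall, \emph{Diffeomorphisms of 4-manifolds}, J. London Math. Soc. 39 (1964), 131--140.

\end{thebibliography}

\end{document}
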